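\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Isom}{Isom}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\bdy}{\partial}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\Prob}{\mathbf P}

\begin{document}

\title{Maximally symmetric random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the symmetries of all model geometries of a random group $\Gamma$ in the few-relator model. The first theorem says that every locally compact group containing $\Gamma$ as a uniform lattice is a semidirect product of a compact group with $\Gamma$. This proves, for the few-relator model, the conjecture of Margolis, Shepherd, Stark and Woodhouse that random groups are graphically discrete. The second theorem says that $\Gamma$ is its own abstract commensurator. Both theorems hold for any fixed numbers $m\ge2$ of generators and $k\ge1$ of relators.
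\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated group. Following Mosher, Sageev and Whyte \cite{MSW}, call a proper metric space $Y$ a \emph{model geometry} for $\Gamma$ if it carries a proper, cocompact, isometric action of $\Gamma$. Cayley graphs are examples, and two questions measure whether there are better ones:
\begin{enumerate}
\item Can the locally compact group $\Isom Y$ be essentially larger than $\Gamma$?
\item Can $Y$ also be a model geometry for a group essentially different from $\Gamma$?
\end{enumerate}

For several classical families the answer to (1) is yes, and the possibilities are known. Furman \cite{Furman} treats lattices in simple Lie groups. For virtually free groups the best model geometries are the maximally symmetric trees of \cite{MSW}. Bader, Furman and Sauer \cite{BFS2} have a structure theorem for a much wider class of groups, but it leaves open when a given group is a uniform lattice in a totally disconnected group in an interesting way.

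For a typical group one expects the answer no. Margolis, Shepherd, Stark and Woodhouse \cite{MSSW} call $\Gamma$ \emph{graphically discrete} if, whenever a connected locally finite graph is a model geometry for $\Gamma$, its automorphism group has a compact open normal subgroup. They verify this for many groups, among them hyperbolic groups whose boundary is a sphere of dimension at most $3$ or a Sierpi\'nski carpet. They conjecture that random groups are graphically discrete, both in the few-relator model and in the density model. We prove the conjecture in the few-relator model, in a form that covers all model geometries.

\paragraph{Statements of results}
Fix $m\ge2$ and $k\ge1$. A \emph{random group} is
$$\Gamma=\langle a_1,\ldots,a_m\mid r_1,\ldots,r_k\rangle,$$
where the $r_i$ are independent, and $r_i$ is uniformly distributed among the cyclically reduced words of a given length $\ell_i\in[0.99\ell,\ell]$. A property holds \emph{generically} if its probability tends to $1$ as $\ell\to\infty$, uniformly in the $\ell_i$. This covers both usual conventions, in which the relators have length exactly $\ell$ or at most $\ell$.

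\begin{theorem}[Random groups are maximally symmetric]
\label{TheoremEnvelope}
Generically, every locally compact group containing $\Gamma$ as a discrete, cocompact subgroup has the form $K\rtimes\Gamma$, with $K$ a compact open normal subgroup.
\end{theorem}

\begin{theorem}[Random groups have no hidden symmetries]
\label{TheoremComm}
Generically, every isomorphism between finite index subgroups of $\Gamma$ is the restriction of an inner automorphism of $\Gamma$.
\end{theorem}

\begin{corollary}
\label{CorollaryRigid}
Generically, $\Gamma$ is graphically discrete, and every group that shares a model geometry with $\Gamma$ maps with finite kernel onto a finite index subgroup of $\Gamma$.
\end{corollary}

The closest earlier results that we know of are these. Kapovich, Schupp and Shpilrain \cite{KSS} proved that generic one-relator groups have no outer automorphisms; Theorem~\ref{TheoremComm} extends this to isomorphisms of finite index subgroups. For hyperbolic groups in general, Lazarovich \cite{Laz} proved that such isomorphisms preserve the index, a fact we use for Theorem~\ref{TheoremComm}. Lazarovich, Krishna and Mj \cite{LKM} bounded their average distortion when the group is geometrically rigid and residually finite. Our results do not cover the density model, for a reason given at the end of the paper.

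The plan of the proof has a parallel in \cite{MSW}. There, a larger group of symmetries of a tree must arise from a \emph{blowup} of the quotient edge-indexed graph followed by a \emph{subcover}, and generic indices allow no proper subcover because symmetries preserve total indices. We work one dimension higher, with the Cayley complex $X$. The index of a path is the number of faces containing it. The analogue of a blowup is a symmetry that replaces the cohomology class of a face by a sum of several such classes. Section~\ref{SectionRecover} shows that a symmetry with no blowup is an automorphism of $X$, and that generic indices force it into $\Gamma$. The edges are recovered there as minimal cuts, as in the work of Cashen and Macura \cite{CM} on line patterns.

Blowups of trees are controlled by a theorem on quasi-actions that has no known counterpart here. We compare volumes instead, as in Gromov's proof of Mostow rigidity and its measurable version \cite{BFS1}. Section~\ref{SectionVolume} shows that a mod~$2$ cycle can be represented with about $\ell/\log\ell$ triangles per face, and cannot be represented with fewer than $0.55\,\ell/\log\ell$. This order of magnitude, and the method of the lower bound, are adapted from the work of Calegari and Walker \cite{CW} on stable commutator length. It follows that a symmetry multiplies the density of a cycle by at most $1.9$, up to a small error. A blowup would double the density of a suitably chosen cycle, and Section~\ref{SectionBlowups} turns this into a proof.

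\section{Preliminaries}

Put $q=2m-1$; all logarithms are to base $q$. Put
$$P=\lceil3\log\ell\rceil,\qquad L=\ell/\log\ell,\qquad n=(\ell_1+\cdots+\ell_k)/m.$$
Throughout, $\ell$ is large, and $o(1)$ denotes a quantity bounded by a function of $m,k,\ell$ that tends to $0$ as $\ell\to\infty$.

\subsection{Generic relators}

Regard each $r_i$ as written around a circle of $\ell_i$ \emph{positions}. An \emph{arc} is an interval of at most $9P$ positions. A \emph{pattern} consists of at most ten arcs, which may overlap, and a partition of their disjoint union into at most $17$ pairs of intervals. The intervals of each pair are identified by a translation or a reflection, and no position may be identified with itself. The \emph{length} of the pattern is the number of identified pairs of positions. The pattern is \emph{fulfilled} if letters identified by a translation are equal and letters identified by a reflection are inverse.

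The treatment of overlaps in the next proof follows Ollivier \cite{Ollivier}.

\begin{lemma}[Patterns]
\label{LemmaPatterns}
Generically, every fulfilled pattern with $a$ arcs has length at most $1.01\,a\log\ell$.
\end{lemma}

\begin{proof}
Merging overlapping arcs gives disjoint intervals $J_1,J_2,\ldots$. Let $J_i$ be made of $\mu_i$ arcs, and number the intervals so that $\mu_1\ge\mu_2\ge\cdots$. Order their positions first by $i$ and then along $J_i$. Call a position \emph{forced} if it is identified with an earlier one, and let $\kappa_i$ be the number of forced positions in $J_i$. A position of $J_i$ lies in at most $\mu_i$ arcs, so the length of the pattern is at most $\sum\mu_i\kappa_i$. By Abel summation it suffices to prove that generically all fulfilled patterns satisfy
$$\kappa_1+\cdots+\kappa_s\le1.01\,s\log\ell\qquad\text{for all }s.$$

The \emph{type} of a pattern records everything except the locations of the $J_i$; there are $P^{O(1)}$ types. Fix a type and an $s\le10$ that violate the inequality. There are at most $(k\ell)^s$ ways to locate $J_1,\ldots,J_s$. If they contain $j$ positions in all, they have at most $2^sq^{j-\kappa_1-\cdots-\kappa_s}$ reduced fillings that respect the identifications among them. Each filling has probability at most $q^{-j}$. Indeed, there are at least $q^{\ell_i}$ cyclically reduced words of length $\ell_i$, and at most $q^{\ell_i-j'}$ of them have prescribed letters at $j'\ge1$ given positions. So the type is fulfilled with probability at most $(2k)^{10}\ell^{-0.01}$. Now sum over the types.
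\end{proof}

The \emph{index} $N(w)$ of a nontrivial reduced word $w$ is the total number of occurrences of $w$ and $w^{-1}$ in the cyclic words $r_i$.

\begin{lemma}[Indices]
\label{LemmaIndices}
Generically:
\begin{enumerate}
\item $N(w)=(1+o(1))\,nq^{1-\abs w}$ whenever $\abs w\le20$.
\item For distinct generators $a,b$ we have $N(a)\ne N(b)$, and $N(a^2b)$ differs from each of $N(a^2b^{-1})$, $N(a^{-2}b)$, $N(a^{-2}b^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A random reduced word is a path of a primitive Markov chain, and it is cyclically reduced with probability at least $3/4$. So (1) follows from the law of large numbers.

For (2), put $u_0=b^8$, $u_1=b^3a^2b^3$ and $u_2=b^2ab^{-1}a^2b^2$. All three begin and end with $b^2$. Replacing $u_0$ by $u_1$ in a relator changes each of the first three differences in (2) by a fixed nonzero amount. Replacing $u_0$ by $u_2$ does the same for the fourth. Cut $r_1$ into blocks of eight letters. The number of blocks equal to $u_0$ or $u_j$ tends to infinity in probability. Given the places of these blocks and all other letters, the choices between $u_0$ and $u_j$ are independent and fair. So each difference vanishes with probability tending to $0$.
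\end{proof}

\emph{From now on we fix a presentation satisfying Lemmas~\ref{LemmaPatterns} and~\ref{LemmaIndices}.}

\subsection{The Cayley complex}

By Lemma~\ref{LemmaPatterns} with two arcs, no word of length $P$ occurs twice in the cyclic words $r_i^{\pm1}$. So the presentation is $C'(1/6)$ and has no proper powers. Let $X$ be its Cayley complex, with the edge metric $d$ on its vertex set $\Gamma$. We use the following standard facts; see \cite[Chapter~V]{LS} and \cite[\S2]{GS}.
\begin{itemize}
\item $X$ is contractible, and $\Gamma$ is torsion-free, hyperbolic and nonelementary. It acts freely on the faces, with $k$ orbits.
\item The boundary $\bdy f$ of each face is an isometrically embedded circle. Two distinct faces that meet do so in a path of length less than $P$.
\item (Greendlinger's lemma.) A simple closed edge path either bounds a face, or contains two edge-disjoint subpaths, each of which lies on some face $f$ and has length at least $\abs{\bdy f}-3P$.
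\end{itemize}
In particular, balls of radius $\ell/4$ are trees. A path labelled by a reduced word $w$ with $\abs w\le20$ lies on exactly $N(w)$ faces.

\subsection{Cycles and classes}

All coefficients are in $\mathbf Z/2$, and we identify a chain or cochain with its support. A \emph{cycle} is a set of faces, usually infinite, that covers each edge an even number of times. The cycles form a compact group. A \emph{relation} is a set of faces of the form $\delta\beta$, where $\beta$ is a finite set of edges. Thus $\delta e$ is the set of faces containing the edge $e$. The group
$$D=H^2_c(X;\mathbf Z/2)$$
consists of the finite sets of faces modulo relations, and it pairs with the cycles. The \emph{weight} of a class in $D$ is the least size of a representative. Let $\F\subset D$ be the set of classes $[f]$ of single faces.

For any set $\Theta$ of faces, the transpose of the map $\beta\mapsto\delta\beta\cap\Theta$ is the boundary map on subsets of $\Theta$. Linear duality therefore gives:
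\begin{enumerate}
\item[(D1)] A class that pairs trivially with every cycle contained in $\Theta$ has a representative disjoint from $\Theta$.
\item[(D2)] If $\Theta$ meets every nonempty relation, then every set of faces agrees outside $\Theta$ with some cycle.
\end{enumerate}

Let $\Delta$ be the simplicial complex whose simplices are the finite subsets of $\Gamma$. Choose equivariant chain maps $\theta\colon C_*(X)\to C_*(\Delta)$ and $\psi\colon C_*(\Delta)\to C_*(X)$ that are the identity on vertices. We take $\psi$ to send each $1$-simplex to a geodesic, and each triangle to the faces of a van Kampen diagram, counted mod~$2$. A quasi-isometry $\phi$ of $\Gamma$ acts on the chains of $\Delta$. The chain map $\psi\phi\theta$ induces an automorphism $\phi_*$ of the group of cycles, and a dual automorphism $\phi^*$ of $D$. These are functorial, do not depend on the choices, and depend on $\phi$ only up to bounded distance \cite[Chapter~5]{Roe}. So quasi-isometries act on $D$ by $\phi\cdot\xi=(\phi^*)^{-1}\xi$, extending the action of $\Gamma$.

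\subsection{Densities and couplings}

A random collection of objects lying over $X$ or $\Delta$ is \emph{invariant} if its law is $\Gamma$-invariant. Its \emph{density} $\norm{\cdot}$ is the expected number of its members that lie over a fixed set of orbit representatives. For instance, the set of all faces has density $k$. Densities can be computed by double counting; this is the mass transport principle \cite{AL}. When we make infinitely many choices from finite sets, we make them uniformly and independently, which preserves invariance.

A \emph{coupling} is a $\sigma$-finite measure space $\Omega$ with:
\begin{itemize}
\item commuting, free, measure preserving left and right actions of $\Gamma$, each having a fundamental domain of measure $1$;
\item a measurable family $(\phi_\omega)_{\omega\in\Omega}$ of quasi-isometries of $\Gamma$, with uniform constants, such that $\phi_{\gamma\omega\gamma'}(x)=\gamma\phi_\omega(\gamma'x)$.
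\end{itemize}
We think of $\phi_\omega$ as going from a source copy of $X$ to a target copy, and write $\omega_*,\omega^*$ for the induced maps.

A random \emph{source object} has a law that depends measurably on $\omega$, and is translated by $\gamma'^{-1}$ when $\omega$ is replaced by $\gamma\omega\gamma'$. It becomes invariant when $\omega$ is chosen at random in $\Gamma\backslash\Omega$, so it has a density. \emph{Target objects} are defined in the same way, using $\gamma$ and $\Omega/\Gamma$. Double counting remains valid between source and target. Given an invariant incidence relation, both counts of the incident pairs equal the measure, modulo $\Gamma\times\Gamma$, of the set of triples formed by $\omega$ and an incident pair.

\section{Recovering the Cayley complex from its faces}
\label{SectionRecover}

In this section we prove:

\begin{proposition}
\label{PropositionRecover}
The classes $[f]$ are nonzero and distinct. Every automorphism of the group $D$ that preserves $\F$ is given by a unique element of $\Gamma$.
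\end{proposition}

\subsection{Faces turn outward}

Fix vertices $o,v$, and put $h=d(o,\cdot)$. Let $\eta$ be a geodesic from $v$ to $o$, parametrized by arc length. At most one face contains $\eta[0,P]$, and at most one face $f_0$ contains $\eta[P,2P]$. Call these faces \emph{exceptional}. Put $I=\eta\cup\bdy f_0$, or $I=\eta$ if there is no $f_0$. Inside the ball of radius $2P$ about $v$, the set $\bdy f_0$ is a segment ending at $\eta(2P)$. So for each $j\le P$, at most one reduced path of length $j$ from $v$ lies in $I$ without lying in $\eta$.

\begin{lemma}
\label{LemmaOutward}
Let $f$ be a nonexceptional face containing $v$. Let $\alpha$ be a reduced path in $\bdy f$ from $v$ to $x$, of length at most $\abs{\bdy f}/2$. Let $y$ be the endpoint of the longest initial subpath of $\alpha$ contained in $I$. Then
$$h(x)=h(y)+d(y,x)\qquad\text{or}\qquad h(x)\ge h(v)+\ell/4.$$
\end{lemma}

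\begin{proof}
Let $x_0$ be the endpoint of the common initial subpath of $\alpha$ and $\eta$, so that $d(v,x_0)<P$. Let $\zeta$ be the reduced path that goes from $o$ to $x_0$ along $\eta$, and then to $x$ along $\alpha$. Suppose a subpath of $\zeta$ lies on a face $f'$ and has edges on both sides of $x_0$. If $f'\ne f$, its part in $\alpha$ is shorter than $P$. If $f'=f$, then $x_0=v$, and its part in $\eta$ is shorter than $P$. So every subpath of $\zeta$ on a face $f'$ has length at most $\abs{\bdy f'}/2+P$. By Greendlinger's lemma, $\zeta$ is embedded.

Let $\eta'$ be a geodesic from $x$ to $o$, and follow it as long as it runs along $\zeta$, to a point $y'$. If $y'\in\eta$, then $\zeta$ is a geodesic and the first alternative holds. Otherwise let $o'$ be the next point of $\eta'$ on $\zeta$. The subpaths of $\zeta$ and $\eta'$ between $o'$ and $y'$ form a simple loop. By Greendlinger's lemma this loop has a subpath on some face $f'$, of length at least $\abs{\bdy f'}-3P$, that does not have $o'$ in its interior. This subpath is too long to lie in $\zeta$ or in $\eta'$. So it consists of a subpath $\zeta_1$ of $\zeta$ ending at $y'$, followed by the subpath of $\eta'$ from $y'$ to some point $y''$. Since $\eta'$ is geodesic, $\zeta_1$ has length at least $\abs{\bdy f'}/2-3P$.

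If $f'\ne f$, then $\zeta_1$ has fewer than $P$ edges in $\alpha$. It therefore contains $\eta[P,2P]$ and the part of $\alpha$ from $x_0$ to $y'$. Hence $f'=f_0$, and $y$ lies between $y'$ and $x$. So $y\in\eta'$, which gives the first alternative.

If $f'=f$, then $\zeta_1$ starts within $3P$ of $v$, so $d(v,y'')\le6P$. Also $d(y',y'')\ge\abs{\bdy f}/2-4P$. Hence $h(x)\ge h(y'')+d(y',y'')\ge h(v)+\ell/4$.
\end{proof}

Every reduced path of length at most $10$ from $v$ lies on a nonexceptional face. So along such a path, $h$ increases at every step once the path has left $I$. In particular, every edge at $v$ that is not in $I$ is \emph{ascending}, meaning that $h$ increases along it.

\subsection{Light relations}

\begin{lemma}
\label{LemmaExposure}
Let $\delta\beta$ be a nonempty relation, and let $o$ be a vertex. After a coboundary is added to $\beta$, there is a vertex $v$, with $h(v)=H$ say, such that:
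\begin{enumerate}
\item Every edge of $\beta$ has an endpoint with $h\le H$.
\item For some reduced path of length $3$, all but at most two of the faces containing it belong to $\delta\beta$.
\item At least $0.6n$ faces of $\delta\beta$ contain $v$ and have no vertex with $h<H-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\beta$ modulo coboundaries, and $H\ge0$, so that (1) holds with $H$ minimal. Whenever a vertex of level $H$ has all its ascending edges in $\beta$, add the coboundary of that vertex. By minimality of $H$, one of two cases now holds.
\begin{enumerate}
\item[(a)] Some vertex $v$ of level $H$ has ascending edges $e_1,e_2$ with $\beta(e_1)\ne\beta(e_2)$. At most one of them lies in $I$, so we may assume $e_1\not\subset I$.
\item[(b)] No edge ascending from level $H$ lies in $\beta$, and some edge $e_2\in\beta$ has both endpoints at level $H$. Let $v$ be one endpoint, and let $e_1\not\subset I$ be an edge at $v$.
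\end{enumerate}
In both cases, at least $q-1$ of the $q$ continuations $e_3$ of $e_2$ satisfy $e_2e_3\not\subset I$. Call these \emph{good}. Consider a nonexceptional face containing $e_1^{-1}e_2e_3$, with $e_3$ good. By Lemma~\ref{LemmaOutward}, its only vertices with $h\le H$ are $v$ and, in case (b), the other endpoint of $e_2$. So exactly one of its edges lies in $\beta$. This proves (2).

For (3), let $e_1,e_2,e'_3,\ldots,e'_{2m}$ be the edges at $v$. Choose independent, uniformly random reduced paths $\tau_1,\ldots,\tau_{2m}$ of length $10$ that start with these edges. Let $u_i$ be the sum of $\beta$ along $\tau_i$. As above, $u_1\ne u_2$ whenever the second edge of $\tau_2$ is good. So $\Prob(u_1\ne u_2)\ge(q-1)/q$. For each $j\ge3$ we have $\Prob(u_1\ne u_j)+\Prob(u_2\ne u_j)\ge\Prob(u_1\ne u_2)$. Therefore
$$\sum_{i<j}\Prob(u_i\ne u_j)\ge q\,\Prob(u_1\ne u_2)\ge q-1.$$
By Lemma~\ref{LemmaIndices}(1), at least $(2/3-o(1))n$ faces through $v$ contain an odd number of edges of $\beta$ within ten steps of $v$.

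Discard the exceptional faces, and those faces that stay in $I$ for five steps from $v$ in some direction. There are at most $(2q^{-4}+o(1))n$ of these, so at least $0.6n$ faces remain. By Lemma~\ref{LemmaOutward}, each remaining face has $h\ge H-4$ everywhere, and $h>H$ at all vertices ten or more steps from $v$. So it belongs to $\delta\beta$.
\end{proof}

\begin{lemma}
\label{LemmaLight}
A nonempty relation either equals $\delta e$ for an edge $e$, and then has $(1+o(1))n$ faces, or has at least $1.2n$ faces.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{LemmaExposure} with any base point, to get a vertex $v_1$ lying on at least $0.6n$ faces of $\delta\beta$. Apply it again with $o=v_1$. If now $H\ge5$, part (3) gives $0.6n$ more faces, none of which contains $v_1$.

Suppose $H\le4$. Among the subtrees $Y$ of the ball of radius $4$ about $v_1$, choose a minimal one such that, after a coboundary is added, every edge of $\beta$ has an endpoint in $Y$. A face that meets $Y$ does so in a connected set.

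If $Y$ is a single vertex and $\beta$ has $j$ edges, then $\delta\beta$ has $(1+o(1))j(2m-j)n/q$ faces. For $j=1$ or $2m-1$ it is of the form $\delta e$. For $2\le j\le2m-2$ it has at least $(4/3-o(1))n$ faces.

Otherwise $Y$ has two leaves. By minimality, $\beta$ is not constant on the $q$ edges that leave $Y$ at a leaf. So at least $(1-o(1))(q-1)n/q$ faces of $\delta\beta$ meet $Y$ in that leaf alone. The two leaves give at least $(4/3-o(1))n$ faces.
\end{proof}

\subsection{There is no proper subcover}

\begin{proof}[Proof of Proposition~\ref{PropositionRecover}]
The first sentence follows from Lemma~\ref{LemmaLight}. An automorphism of $D$ that preserves $\F$ permutes the faces and preserves the set of relations. By Lemma~\ref{LemmaLight} it permutes the sets $\delta e$.

For distinct edges $e,e'$, the set $\delta e\cap\delta e'$ has $(1+o(1))n/q$ members if the edges are adjacent. Otherwise it has at most $(1+o(1))n/q^2$ members, because if it has two, then all of them contain the unique short path through $e$ and $e'$. So we obtain a permutation of the edges that preserves adjacency. The maximal sets of pairwise adjacent edges are the stars of the vertices. Hence the permutation comes from an automorphism of $X$, which induces the given permutation of the faces.

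This automorphism preserves the number of faces containing each path. By Lemma~\ref{LemmaIndices}(2), it takes $a$-edges to $a$-edges for each generator $a$. It therefore takes a path labelled $a^2b$ to one labelled $a^{\pm2}b^{\pm1}$, and by the same lemma both signs are positive. So it preserves labels and orientations, and is an element of $\Gamma$. That element is unique because $\Gamma$ acts freely on the faces. Finally, $\F$ generates $D$.
\end{proof}

\section{Comparing volumes}
\label{SectionVolume}

\subsection{Building cycles from few triangles}

\begin{lemma}
\label{LemmaUpper}
The chain map $\theta$ can be chosen so that every invariant random cycle $z$ satisfies
$$\norm{\theta z}\le\bigl(1.02\norm z+o(1)\bigr)L.$$
\end{lemma}

\begin{proof}
Put $p=\lfloor0.99\log\ell\rfloor$, and let $\theta$ send each edge to the corresponding $1$-simplex. Call a $1$-simplex $\{x,y\}$ with $d(x,y)\le p$ a \emph{chord}. For each chord, choose equivariantly a chain of at most $p$ triangles whose boundary is the chord plus the geodesic from $x$ to $y$. The set of all triangles used in these chains has density at most $pq^p=o(L)$.

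Mark, equivariantly, $\lceil\abs{\bdy f}/p\rceil$ vertices on each face $f$, at most $p$ apart. They span a polygon of chords, which we triangulate with at most $\ell/p\le1.02L$ triangles. Let $\theta f$ be the sum of these triangles and the chains attached to the sides of the polygon. Since we work mod~$2$, each triangle of those chains occurs at most once in $\theta z$. The bound follows.
\end{proof}

\subsection{Reduced gluings}

A \emph{gluing} consists of finitely many copies of each face, called \emph{discs}, and for each edge a partition into pairs of the discs containing that edge. It \emph{carries} the cycle of faces that have an odd number of copies. It is \emph{reduced} if two copies of the same face are never paired. At each vertex, the pairings arrange the discs containing that vertex into \emph{rings}, each of some length $j\ge2$.

For an invariant random gluing, let $F,B,V$ be the densities of discs, pairs and rings. The sum of $j-2$ over all rings has density
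$$t=2(B-V).$$

\begin{lemma}
\label{LemmaGluing}
Let $c$ be an invariant random $2$-cycle in $\Delta$ whose triangles have uniformly bounded diameter. Then $\psi c$ is carried by an invariant random reduced gluing with $F<\infty$ and $t\le\norm c+2F$.
\end{lemma}

\begin{proof}
\emph{Step 1: a surface.} Each $1$-simplex lies in an even number of triangles of $c$. Pair these triangles and glue them, to obtain a triangulated surface without boundary. The chosen van Kampen diagrams map it properly to $X$. A compact component contributes a finite cycle to $\psi c$, and finite cycles vanish because $X$ is contractible and $2$-dimensional. Discard the compact components, and call the remaining surface $S$. It has $3/2$ edges per triangle, so its Euler characteristic has density $\chi\ge-\norm c/2$.

Passing to the pictures dual to the diagrams, we divide $S$ into:
\begin{itemize}
\item discs, mapped to faces;
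\item bands joining two discs, and annuli, each projected onto an edge;
\item compact connected regions, each mapped to a vertex.
\end{itemize}
Finitely many of these lie over each cell of $X$. The discs and bands define a gluing that carries $\psi c$, and its rings are the boundary circles of regions that meet discs. Let $\chi_R$ be the density of the sum of the Euler characteristics of the regions. This decomposition and the triangulation have a common subdivision with boundedly many cells in each triangle. So
$$\chi=F-B+\chi_R.$$

\emph{Step 2: $\chi_R\le V$.} Form a graph with a node for each region and an edge for each annulus. A region with $b$ boundary circles has Euler characteristic at most $2-b$. So the total Euler characteristic of the regions in a finite component of this graph is at most $2$ minus its number of rings. There is at least one ring, since $S$ has no compact component. Hence this total is at most the number of rings.

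In the union of the infinite components, edges are at least as dense as nodes. To see this, mark each node independently with probability $\epsilon$, and assign to each unmarked node an edge leading toward a nearest marked node. The assignment is injective, and $\epsilon$ is arbitrary. So the infinite components contribute at most $0$ to $\chi_R$. This proves $\chi_R\le V$, and therefore
\begin{equation}
\label{EquationEuler}
t\le2F-2\chi\le2F+\norm c.
\end{equation}

\emph{Step 3: cancellation.} Suppose a band joins two discs over the same face $f$. The union of the three is a disc in $S$. Refill it with $\abs{\bdy f}-1$ parallel strips, joining the corresponding sides of the two old discs. This removes two discs, lowers the number of bands by $\abs{\bdy f}$, and lowers the total Euler characteristic of the regions by $\abs{\bdy f}-2$. So it changes neither $S$, nor $F-B+\chi_R$, nor the cycle carried.

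Over each face choose a maximal family of disjoint pairs of discs that can be cancelled in this way, and cancel them all. Repeat this indefinitely. Step 2 applies after each round, so \eqref{EquationEuler} always holds. The number of discs over each face is eventually constant, and hence so is the pairing over each edge. The limiting gluing is reduced and carries $\psi c$. It satisfies \eqref{EquationEuler}, by Fatou's lemma for $t$ and dominated convergence for $F$.
\end{proof}

\begin{lemma}
\label{LemmaLower}
For $c$ as in Lemma~\ref{LemmaGluing}, we have $\norm c\ge0.55L\norm{\psi c}$.
\end{lemma}

\begin{proof}
Take the reduced gluing of Lemma~\ref{LemmaGluing}. The rings of length at least $3$ cut the boundary of each disc into \emph{pieces}. Along each piece the disc is paired with a single other disc. That disc lies over a different face, so pieces have length less than $P$.

Form the dual surface. It has a vertex for each disc, an edge for each pair of glued pieces, and a $j$-gon for each ring of length $j\ge3$. Give each edge the length of its pieces. Cut each $j$-gon into $j-2$ triangles by diagonals of length $0$. The triangles then have density $t$, and the total edge length has density $B$. Every vertex has valence at least $0.99\ell/P>9$.

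A \emph{fan} consists of nine consecutive edges at a vertex, called spokes, and the eight rim edges that complete the triangles between them. The nine spokes occupy an arc of the central disc. Each spoke and its adjacent rim edges occupy an arc of the disc at its far end. The $17$ edges identify subintervals of these ten arcs in pairs. No position is identified with itself, since two different faces cannot contain the same edge at the same position of the same relator. So a fan gives a fulfilled pattern. By Lemma~\ref{LemmaPatterns}, its edges have total length at most $10.1\log\ell$.

The fans have density $3t$. Each edge occurs in fans $18$ times as a spoke and $16$ times as a rim edge. Hence $34B\le30.3\,t\log\ell$. Since $2B\ge0.99\ell F$, this gives $t\ge0.555LF$. Therefore
$$\norm c\ge(0.555L-2)F\ge0.55LF\ge0.55L\norm{\psi c}.\qedhere$$
\end{proof}

\begin{proposition}[Volume inequality]
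\label{PropositionVolume}
For every coupling and every random source cycle $z$,
$$\norm{\omega_*z}\le1.9\norm z+o(1).$$
The error term does not depend on the coupling or on $z$.
\end{proposition}

\begin{proof}
Put $c=\phi_\omega\theta z$, so that $\omega_*z=\psi c$. The triangles of $c$ have bounded diameter. Each is the image of a triangle of $\theta z$, so $\norm c\le\norm{\theta z}$ by double counting. Now apply Lemmas~\ref{LemmaUpper} and~\ref{LemmaLower}, and note that $1.02/0.55<1.9$.
\end{proof}

\section{Ruling out blowups}
\label{SectionBlowups}

To use Proposition~\ref{PropositionVolume} we need many cycles. We show that any set of faces can be made into a cycle by a change of small density.

\begin{lemma}
\label{LemmaTheta}
There is an invariant random set $\Theta$ of faces that meets every nonempty relation and satisfies $\Prob(f\in\Theta)=o(1)$ for each face $f$.
\end{lemma}

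\begin{proof}
Select each face independently with probability $\ell^{-1/2}$. Call a reduced path of length $3$ \emph{deficient} if it lies on fewer than three selected faces. The path lies on at least $n/(2q^2)$ faces in all, so it is deficient with probability $o(1/\ell)$. Let $\Theta$ consist of the selected faces and all faces containing a deficient path. Then $\Prob(f\in\Theta)=o(1)$. Every reduced path of length $3$ lies on at least three faces of $\Theta$, so Lemma~\ref{LemmaExposure}(2) completes the proof.
\end{proof}

Let $y$ be a random source set of faces, and take $\Theta$ independent of $\omega$ and $y$. By (D2), the cycles that agree with $y$ outside $\Theta$ form a coset of the compact group of cycles contained in $\Theta$. The \emph{completion} of $y$ is a cycle $z$ chosen from this coset according to Haar measure. Proposition~\ref{PropositionVolume} gives
\begin{equation}
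\label{EquationCompletion}
\norm{\omega_*z}\le1.9\norm y+o(1).
\end{equation}

\begin{proposition}[Most faces go to faces]
\label{PropositionMost}
For every coupling, the set of target faces $f'$ with $\omega^*[f']\notin\F$ has density at most $1/10$.
\end{proposition}

\begin{proof}
Choose a representative $A(\omega,f')$ of least size for the nonzero class $\omega^*[f']$. We can do this measurably and equivariantly, because $\Gamma\times\Gamma$ acts freely on the pairs $(\omega,f')$ with a measurable fundamental domain. Then $f'\in\omega_*z$ if and only if $A(\omega,f')$ contains an odd number of faces of $z$.

Put $W=200k$. Call $f'$ \emph{heavy} if $A(\omega,f')$ has more than $W$ members, and \emph{light} otherwise. Let $b_1$ be the density of heavy faces. Let $b_2$ be the density of light faces for which $A(\omega,f')$ has at least two members. We must show that $b_1+b_2\le1/10$.

\emph{Step 1: heavy faces.} Let $y$ contain each face independently with probability $1/W$, and let $z$ be its completion. Fix $\omega$, $\Theta$ and a heavy face $f'$. If some cycle contained in $\Theta$ pairs nontrivially with $\omega^*[f']$, then $f'\in\omega_*z$ with probability $1/2$. Otherwise, by (D1), the class has a representative disjoint from $\Theta$. This representative has more than $W$ members, and $z$ agrees with $y$ on it. So $f'\in\omega_*z$ with probability at least $\frac12(1-(1-2/W)^W)>1/4$. By \eqref{EquationCompletion},
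$$b_1\le7.6k/W+o(1)=0.038+o(1).$$

\emph{Step 2: light faces.} Call a source face $f$ \emph{incident} to a target face $f'$ if $f'$ is light and $f\in A(\omega,f')$. Let $\Phi$ be the set of source faces incident to at least two target faces. Let $e$ be the density of incident pairs with $f\in\Phi$. Clearly $e\ge2\norm\Phi$. Counted in the target, the incident pairs have density at least $k-b_1+b_2$. Counted in the source, those with $f\notin\Phi$ have density at most $k$. Hence $e\ge b_2-b_1$.

Put $s=1/(100W)$. Let $y$ contain each face of $\Phi$ independently with probability $s$, and let $z$ be its completion. Suppose $f'$ is light and is incident to $j$ faces of $\Phi$. With probability at least $js(1-s)^W\ge0.99js$, exactly one face of $A(\omega,f')$ lies in $y$. With probability $1-o(1)$, none lies in $\Theta$. When both events occur, $f'\in\omega_*z$. So \eqref{EquationCompletion} gives
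$$0.99se-o(1)\le\norm{\omega_*z}\le1.9s\norm\Phi+o(1)\le0.95se+o(1).$$
Thus $e=o(1)$, and $b_1+b_2\le2b_1+e\le0.076+o(1)$.
\end{proof}

\section{Determining the symmetry groups}

In both proofs below, a group acts on $D$ and nearly preserves $\F$, and averaging shows that it preserves $\F$ exactly. Let $f_1,\ldots,f_k$ represent the orbits of faces.

\subsection{Proof of Theorem~\ref{TheoremEnvelope} and Corollary~\ref{CorollaryRigid}}

Let $\Gamma$ be discrete and cocompact in $G$. Then $G$ is unimodular. Choose a relatively compact Borel set $E\ni1$ with $G=\bigsqcup_\gamma\gamma E$, and a Haar measure $\mu$ with $\mu(E)=1$. Define $\phi_g(x)\in\Gamma$ by $gx\in\phi_g(x)E$. Since compact sets meet $\Gamma$ in finite sets, the maps $\phi_g$ are uniformly Lipschitz, and $\phi_g\phi_{g'}$ is uniformly close to $\phi_{gg'}$. So $\Omega=G$ is a coupling, and $G$ acts on $D$, extending the action of $\Gamma$. For $\xi\in D$ put
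$$\nu(\xi)=\mu\{\Gamma g\in\Gamma\backslash G\mid g\xi\in\F\}\in[0,1].$$
The function $\nu$ is $G$-invariant. Proposition~\ref{PropositionMost} says that
\begin{equation}
\label{EquationBad}
\sum_i\mu\{g\Gamma\in G/\Gamma\mid g^{-1}[f_i]\notin\F\}\le1/10.
\end{equation}
Replacing $g$ by $g^{-1}$, we see that $\nu\ge9/10$ on $\F$, and hence on $G\F$.

Suppose $\xi\in G\F$ is not in $\F$. Put $E_i=\{g\in G\mid g^{-1}[f_i]=\xi\}$. Since $\Gamma$ acts freely on $\F$,
$$\sum_i\mu(E_i)=\nu(\xi)\in[9/10,1].$$
Each $E_i$ is invariant under right multiplication by the stabilizer of $\xi$ in $\Gamma$. If that stabilizer were nontrivial it would be infinite, and each $\mu(E_i)$ would be $0$ or $\infty$. So the stabilizer is trivial, and each $E_i$ injects into $G/\Gamma$. Now \eqref{EquationBad} gives $\sum\mu(E_i)\le1/10$, a contradiction.

Therefore $G$ preserves $\F$. Proposition~\ref{PropositionRecover} gives a homomorphism $\rho\colon G\to\Gamma$ that is the identity on $\Gamma$. Its kernel $K$ is the stabilizer of $[f_1]$, so it is a Borel set. It is a fundamental domain for $\Gamma$, so $\mu(K)=1$. A subgroup of positive Haar measure is open, and an open subgroup of finite Haar measure is compact. Thus $G=K\rtimes\Gamma$ with $K$ compact and open. \qed

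\begin{proof}[Proof of Corollary~\ref{CorollaryRigid}]
Let $Y$ be a model geometry for $\Gamma$. Being torsion-free, $\Gamma$ acts faithfully, so it is discrete and cocompact in $\Isom Y$. Hence $\Isom Y=K\rtimes\Gamma$. When $Y$ is a graph, the same applies to its automorphism group, which gives graphical discreteness. If $\Lambda$ acts properly and cocompactly on $Y$, then the composition $\Lambda\to\Isom Y\to\Gamma$ has finite kernel, because $K$ is compact. Its image is cocompact, and so has finite index.
\end{proof}

\subsection{Proof of Theorem~\ref{TheoremComm}}

Let $\C$ be the abstract commensurator of $\Gamma$: the group of isomorphisms between finite index subgroups, two being identified if they agree on a finite index subgroup. Since $\Gamma$ has unique roots and trivial centre, it embeds in $\C$ by conjugation. Each element of $\C$ determines a quasi-isometry up to bounded distance, so $\C$ acts on $D$, extending the action of $\Gamma$. We use the theorem of Lazarovich \cite{Laz} that isomorphic finite index subgroups of a nonelementary hyperbolic group have the same index.

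Let $\alpha\in\C$, and put $\Gamma_1=\Gamma\cap\alpha^{-1}\Gamma\alpha$ and $\Gamma_2=\alpha\Gamma_1\alpha^{-1}$. Choose representatives $x_j$ for the right cosets of $\Gamma_1$, and define $\phi_\alpha(xx_j)=\alpha x\alpha^{-1}$ for $x\in\Gamma_1$. The formula $\phi_{\gamma\alpha\gamma'}(x)=\gamma\phi_\alpha(\gamma'x)$ is then well defined on $\Omega=\Gamma\alpha\Gamma$. Since $[\Gamma:\Gamma_1]=[\Gamma:\Gamma_2]$, counting measure divided by this index makes $\Omega$ a coupling. By Proposition~\ref{PropositionMost},
\begin{equation}
\label{EquationComm}
\F\setminus\alpha\F\ \text{ has at most }\ \tfrac1{10}[\Gamma:\Gamma_2]\ \text{ orbits under }\Gamma_2.
\end{equation}

The group $\Gamma$ acts freely on $\mathcal O=\C\F$. Indeed, the stabilizer of $\alpha[f]$ meets $\Gamma_2$ trivially, so it is finite, and hence trivial. For each finite index subgroup $\Gamma'$, let $\mathcal H_{\Gamma'}$ be the Hilbert space of $\Gamma'$-invariant real functions $u$ on $\mathcal O$ for which
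$$\abs u^2=\frac1{[\Gamma:\Gamma']}\sum_{\xi\in\Gamma'\backslash\mathcal O}u(\xi)^2$$
is finite. The inclusions among these spaces are isometric. Let $\mathcal H$ be the completion of their union. Since $\C$ preserves indices, it acts on $\mathcal H$ by isometries. Averaging over finite quotients shows that the vectors fixed by $\Gamma$ are those of $\mathcal H_\Gamma$.

By \eqref{EquationComm}, $\abs{\alpha1_\F-1_\F}^2\le1/5$ for all $\alpha\in\C$. Let $u$ be the vector of least norm in the closed convex hull of the orbit of $1_\F$. It is fixed by $\C$, so it is a $\C$-invariant function in $\mathcal H_\Gamma$. At every point it differs from $1_\F$ by at most $\sqrt{1/5}<1/2$. Hence $\F=\{u>1/2\}$ is $\C$-invariant.

Proposition~\ref{PropositionRecover} now gives a homomorphism $\rho\colon\C\to\Gamma$ that is the identity on $\Gamma$. If $\alpha$ is an isomorphism between finite index subgroups and $x$ lies in its domain, then
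$$\alpha(x)=\rho(\alpha x\alpha^{-1})=\rho(\alpha)\,x\,\rho(\alpha)^{-1}.$$
This completes the proof. \qed

\paragraph{The density model}
The last step of each proof needs the exceptional set in Proposition~\ref{PropositionMost} to have less density than a single orbit of faces. We obtained this from a bound of the form $o(k)$, which suffices because $k$ is fixed. In the density model $k$ grows exponentially with $\ell$, and such a bound would leave many whole orbits uncontrolled. That half of the conjecture in \cite{MSSW} is not settled here.

\end{document}
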